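# Automatic continuity modulo elementary amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let φ be an abstract homomorphism from a completely metrizable or locally compact group to an arbitrary countable group. We prove that φ maps the closure of its kernel onto an elementary amenable group. The non-abelian chief factors of this group are finite, and the group is finite if it is finitely generated. Consequently no infinite finitely generated group is a quotient of a nonprincipal ultraproduct over ℕ, which settles Bergman's problem for finitely generated groups. Every homomorphism from a Polish group onto a countably infinite simple group is continuous. We also characterize the slender groups among countable groups of finite cohomological dimension.

## 1. Introduction

Countable target groups carry the discrete topology. A Hausdorff topological group is *Čech-complete* if it is a $G_\delta$ subset of a compact Hausdorff space. Completely metrizable groups and locally compact groups are Čech-complete. The *elementary amenable* groups form the smallest class containing the finite and abelian groups and closed under subgroups, quotients, extensions and directed unions.

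The *Hawaiian earring group* $\mathbb H$ consists of the words in letters $a_0^{\pm1},a_1^{\pm1},\dots$, indexed by countable linear orders, in which each letter occurs finitely often. Two words are identified if their restrictions to each finite set of letters are equal in the free group. Let $\mathbb H^s$ be the subgroup of words in the letters $a_i$ with $i\ge s$.

A group $H$ is *n-slender* if every homomorphism $\mathbb H\to H$ kills some $\mathbb H^s$. It is *cm-slender* if every homomorphism to $H$ from a completely metrizable group has open kernel.

### The problems and previous results

**Images of ultraproducts.** A group is *ui* if it is a quotient of an ultraproduct of groups over a nonprincipal ultrafilter on ℕ. Bergman [Be] raised the problem of deciding which groups are ui, with infinite finitely generated Burnside groups as a test case. Finite groups are ui, and groups with a nontrivial cm-slender quotient are not. In 2026 Conner, Corson and Kent [CCK] found the first finitely generated torsion groups that are not ui, including Grigorchuk's group. Their method needs a group that is residually of finite exponent and has an abelian subgroup of infinite exponent.

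**Continuity of surjections.** Keppeler, Möller and Varghese [KMV] asked for which discrete groups $H$ every surjection from a locally compact group onto $H$ is continuous. Their sufficient condition excludes divisible subgroups and restricts torsion subgroups. Nikolov and Segal [NS] proved, using the classification of finite simple groups, that finitely generated abstract quotients of compact groups are finite. They also studied countable quotients of a compact group $G$ when $G/G^\circ$ is topologically finitely generated.

For completely metrizable domains, the known theorems need special structure in the target. Examples are a length function or control of roots [Du, CC], acylindrical hyperbolicity [BC], and residual finiteness [CCK].

**Slenderness.** It is an open problem whether every countable torsion-free group with no subgroup isomorphic to $\mathbb Q$ is n-slender and cm-slender; see [Co, CV]. The answer is known to be positive for abelian groups [CC], for residually finite groups [CCK], and for the analogous question with locally compact domains [CV].

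### Results

Our main theorem assumes nothing about the target except countability.

**Theorem A.** *Let $H$ be a countable group. Suppose that either*

- *$\varphi:G\to H$ is a homomorphism from a Čech-complete group, and $K=\varphi(\overline{\ker\varphi})$; or*
- *$\varphi:\mathbb H\to H$ is a homomorphism, and $K=\bigcap_s\varphi(\mathbb H^s)$.*

*In the first case $\overline{\ker\varphi}$ is open. In the second, $K=\varphi(\mathbb H^s)$ for large $s$. In both cases:*

1. *$K$ is elementary amenable.*
2. *Every non-abelian chief factor of $K$ is finite.*
3. *If $K$ is finitely generated, it is finite.*
4. *If $K$ is nontrivial, torsion-free and virtually solvable, it contains $\mathbb Q$.*

The openness and stabilization statements are standard. The new content is (1)–(4).

**Corollary B.** *Every countable ui group is elementary amenable. A finitely generated group, or a countable simple group, is ui if and only if it is finite. In particular, no infinite finitely generated Burnside group is ui.*

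**Corollary C.** *Let $H$ be a countable group that is infinite and simple, or has no nontrivial elementary amenable normal subgroup. Then every homomorphism from a Čech-complete group onto $H$ is continuous.*

This applies, for example, to $\mathrm{PSL}_n(\mathbb Q)$, Thompson's groups $T$ and $V$, and Hall's universal locally finite group.

**Corollary D.** *Let $G$ be a compact group or a connected Čech-complete group. Every countable abstract quotient of $G$ is elementary amenable, and every finitely generated abstract quotient is finite.*

This extends the Nikolov–Segal theorem on finitely generated quotients. Our proof does not use the classification.

**Corollary E.** *Let $H$ be countable.*

1. *$H$ is cm-slender (respectively n-slender) if and only if all its elementary amenable subgroups are.*
2. *Suppose that every elementary amenable subgroup of $H$ is virtually solvable. Then the following are equivalent: $H$ is cm-slender; $H$ is n-slender; $H$ is torsion-free and does not contain $\mathbb Q$.*

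*The hypothesis of (2) holds for virtually solvable groups, linear groups in characteristic zero, and groups of finite cohomological dimension.*

We do not solve the slenderness problem in full. Corollary E reduces it to elementary amenable groups that are not virtually solvable.

### Method

We start from the key idea of Paolini and Shelah [PS], following Shelah [Sh]. Completeness solves infinite chains of equations such as $x_n=d_nx_{n+1}^{k_n}d_n'$. One then projects the solution to a quotient in which the chain has no solution. The idea goes back to Specker, Higman and Dudley.

In [PS], unsolvability comes from normal forms in graph products. We replace normal forms by two diagonal arguments that work in arbitrary countable groups. Section 3 uses infinite systems of equations to program functions on the group. Section 4 builds many chains simultaneously and selects an unsolvable one by König's lemma.

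## 2. Infinite systems of equations

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Tuples are multiplied coordinatewise. A map $K^d\to K^e$ is *polynomial* if each coordinate is given by a word in the variables and in constants from $K$. Polynomial maps respect congruence modulo any normal subgroup. A function *omits* $h$ if $h$ is not in its image.

**Definition.** A group $K$ is *chain-complete* if, for every sequence of polynomial maps $P_n:K^{d_{n+1}}\to K^{d_n}$ with all $d_n$ finite, there are $x_n\in K^{d_n}$ such that
$$x_n=P_n(x_{n+1})\qquad(n\ge0).$$

Quotients of chain-complete groups are chain-complete. The definition is a several-variable form of the Higman-completeness of Herfort and Hojka [HH]. Chains in several variables also appear in the work of Dixon and Esterle on Fréchet algebras [DE].

**Proposition 2.1.** *If $N$ is a normal subgroup of a Čech-complete group $G$, then $\overline N/N$ is chain-complete.*

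*Proof.* Closed subgroups of $G$ are Čech-complete, so we may assume that $N$ is dense. Write $G=\bigcap_nO_n$, where the $O_n$ are decreasing open subsets of a compact Hausdorff space $X$.

Let $(P_n)$ be a sequence of polynomial maps over $G/N$. We choose polynomial lifts $\tilde P_n$ over $G$ and open neighbourhoods $V_n$ of $1$ in $G^{d_n}$ such that:

- (i) $\tilde P_n(V_{n+1})\subseteq V_n$;
- (ii) for $i\le n$, the closure of $\tilde P_i\circ\dots\circ\tilde P_{n-1}(V_n)$ in $X^{d_i}$ lies in $O_n^{d_i}$.

For $i=n$ the composition is the identity. Regularity of $X$ gives $V_0$. Given $V_n$, take any lift of $P_n$ and multiply its coordinates by elements of the dense subgroup $N$ so that $\tilde P_n(1)\in V_n$. Continuity and regularity then give $V_{n+1}$.

Let $E_n$ be the set of $(x_i)\in\prod_iG^{d_i}$ such that $x_n\in V_n$ and $x_i=\tilde P_i(x_{i+1})$ for all $i<n$. These sets are nonempty, and they decrease by (i). Their closures in the compact space $\prod_iX^{d_i}$ therefore have a common point $x$.

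By (ii), $x\in\prod_iG^{d_i}$. In this subspace the $i$-th equation defines a closed set containing $E_{i+1}$. So $x$ satisfies every equation, and its image modulo $N$ is the required solution. ∎

**Proposition 2.2.** *Let $\varphi:\mathbb H\to H$ be a homomorphism with $H$ countable. The groups $\varphi(\mathbb H^s)$ are eventually equal to a chain-complete group $K$.*

*Proof.* Stabilization is due to Cannon and Conner [CaC]; we recall the argument. If it fails, there are $s_0<s_1<\cdots$ and $g_j\in\mathbb H^{s_j}$ with $\varphi(g_j)\notin\varphi(\mathbb H^{s_{j+1}})$. The infinite products $g_0^{\epsilon_0}g_1^{\epsilon_1}\cdots$, for $\epsilon\in\{0,1\}^{\mathbb N}$, then have pairwise distinct images. This contradicts countability.

Given polynomial maps $P_n$ over $K$, lift the constants of $P_n$ to words in $\mathbb H^n$. Substitute $P_{n+1}$ into $P_n$, then $P_{n+2}$ into the result, and so on, without cancellation. The occurrences of constants produced by this process form a countable linearly ordered word for each coordinate of $x_n$.

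The letter $a_i$ occurs only in constants of $P_0,\dots,P_i$, and so it occurs finitely often. The words therefore lie in $\mathbb H$, and they satisfy the lifted equations by construction. They lie in $\mathbb H^s$ if all the lifts are also chosen in $\mathbb H^s$. Taking $s$ with $\varphi(\mathbb H^s)=K$ and applying $\varphi$ gives a solution in $K$. ∎

A Čech-complete group is a Baire space, so a closed subgroup of countable index is open. Thus, to prove Theorem A, **it suffices to prove (1)–(4) for every countable chain-complete group $K$.**

### Admissible functions

A *system* has countably many variables, and at most one equation
$$y=F_y(y_1,\dots,y_r)$$
for each variable $y$. The variables without an equation are its *inputs*. The system is *acyclic* if the directed graph with the arrows $y\to y_i$ has no directed cycle. Infinite directed paths are allowed.

A function $F:K^d\to K$ is *admissible* if there is an acyclic system with polynomial right-hand sides and inputs $x_1,\dots,x_d$, together with a non-input variable $y$, such that $y=F(x_1,\dots,x_d)$ in every solution. Polynomial functions are admissible.

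**Lemma 2.3.** *Let $K$ be chain-complete. Every acyclic system with admissible right-hand sides has a solution for any prescribed values of its inputs. If there are finitely many inputs and they determine the value of a variable, then that value is an admissible function of the inputs. In particular, compositions of admissible functions are admissible.*

*Proof.* Replace each equation $y=F_y(y_1,\dots,y_r)$ by a copy of a polynomial system defining $F_y$, with output $y$, inputs $y_1,\dots,y_r$ and fresh auxiliary variables. A directed cycle in the result would give one in a single copy or in the original system, so the result is acyclic. Its solutions restrict to solutions of the original system. Both assertions therefore reduce to the solvability of acyclic polynomial systems.

Give each input an equation with constant right-hand side. Enumerate the variables as $y_0,y_1,\dots$, adding dummy variables if necessary. Choose increasing finite sets $Y_n$ containing $y_0,\dots,y_n$ and all the variables in their equations.

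Consider the assignments on $Y_n$ that satisfy the equations for $y_0,\dots,y_{n-1}$. By acyclicity, they are freely parametrized by their values on $Y_n\setminus\{y_0,\dots,y_{n-1}\}$, and the other coordinates are polynomial functions of these parameters. Restriction from stage $n+1$ to stage $n$ is thus a polynomial map in the parameters. Chain-completeness gives compatible assignments, and their union is a solution. ∎

**Lemma 2.4 (diagonalization).** *Let $K$ be countable and chain-complete. There is no nonempty family $\mathcal F$ of admissible functions $K\to K$ with the following property: for every $F\in\mathcal F$ and $h\in K$, there is an admissible $f:K\to K$ such that $F\circ f$ belongs to $\mathcal F$ and omits $h$.*

*Proof.* Suppose $\mathcal F$ exists, and write $K=\{h_1,h_2,\dots\}$. Choose $f_0\in\mathcal F$ and admissible $f_1,f_2,\dots$ so that $f_0\circ\dots\circ f_n$ belongs to $\mathcal F$ and omits $h_n$. By Lemma 2.3, the system $x_n=f_n(x_{n+1})$ has a solution. But then $x_0\ne h_n$ for every $n$. ∎

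## 3. Non-abelian chief factors

**Theorem 3.1.** *Every non-abelian chief factor of a countable chain-complete group is finite.*

Suppose not. Passing to a quotient, we obtain a countable chain-complete group $K$ with an infinite non-abelian minimal normal subgroup $M$. Then $[M,M]=M$ and $M\cap C_K(M)=1$.

In $K/C_K(M)$, the image of $M$ is an isomorphic minimal normal subgroup. Its centralizer is trivial, because $[x,M]\subseteq C_K(M)$ forces $[x,M]=1$. So we may assume throughout this section that
$$C_K(M)=1.$$

**Lemma 3.2 (selectors).** *Let $1\ne c\in K$ and let $D\subseteq M^d$ be finite. There is a polynomial map $W:K\times K^e\to K^d$ such that, for all $u$ and $z$,*
$$W(1,z)=W(u,1)=1,\qquad W(K\times M^e)\subseteq M^d,\qquad D\subseteq W(c,M^e).$$

*Proof.* The elements $[c^t,z]$, with $t\in K$ and $z\in M$, generate a nontrivial normal subgroup of $K$ contained in $M$. Hence they generate $M$.

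Write each coordinate of each element of $D$ as a product of such elements and their inverses. Replace $c$ by the variable $u$, replace each $z$ by a fresh variable, and keep the elements $t$ as constants. Let $W$ be the product of the resulting tuples of words, one for each element of $D$. To obtain a given element of $D$, set the variables belonging to the other elements equal to $1$. ∎

**Lemma 3.3.** *Every admissible function $K\to M$ with finite image is constant on $M$.*

*Proof.* Suppose not, and let $\mathcal R$ be the set of admissible functions $K\to M$ with finite image. The equivalence relation "$\tau(x)=\tau(y)$ for all $\tau\in\mathcal R$" is invariant under left and right translations. It is therefore congruence modulo a normal subgroup $N$. By assumption $M\not\le N$, so $M\cap N=1$ and $N\le C_K(M)=1$. Thus $\mathcal R$ separates the points of $K$.

Next we show that every function from a finite set $Y\subseteq K^m$ to $M$ is the restriction of a polynomial. This is the commutator argument of Maurer and Rhodes [MR]. Fix $y\in Y$. Call $Y'\subseteq Y\setminus\{y\}$ *good* if every element of $M$ is the value at $y$ of some polynomial equal to $1$ on $Y'$.

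The empty set is good. A singleton $\{y'\}$ is good: choose $i$ with $y_i\ne y_i'$, apply Lemma 3.2 with $c=y_i(y_i')^{-1}$, and use $x\mapsto W(x_i(y_i')^{-1},z)$ with $z$ constant. A union of two good sets is good, by taking products of commutators and using $[M,M]=M$. So $Y\setminus\{y\}$ is good. Multiplying suitable polynomials over all $y\in Y$ proves the assertion.

Now let $D\subseteq K$ be finite. Since $M$ is infinite, there is $a\in M$ with $D\cap Da^{-1}=\emptyset$. Choose a finite tuple $\tau$ of members of $\mathcal R$ that is injective on $D\cup Da^{-1}$. The set $\tau(K)$ is finite, so some polynomial $p$ equals $a$ on $\tau(D)$ and $1$ on the rest of $\tau(K)$. Put
$$f(x)=x\,p(\tau(x)).$$

This function is admissible. It is at most two-to-one, since $f(x)\in\{x,xa\}$. If $\tau(x)\notin\tau(D)$, then $f(x)=x\notin D$. If $\tau(x)\in\tau(D)$, then $x\notin Da^{-1}$, so $f(x)=xa\notin D$. Thus $f$ omits every element of $D$.

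Given a finite-to-one admissible $F$ and $h\in K$, apply this with $D=F^{-1}(h)$. Then $F\circ f$ is finite-to-one and omits $h$. So the family of finite-to-one admissible functions, which contains the identity, contradicts Lemma 2.4. ∎

*Proof of Theorem 3.1.* Let $\mathcal F$ be the family of admissible functions $K\to M$ that are nonconstant on $M$. We show that it contradicts Lemma 2.4.

Fix $1\ne b\in M$. For any distinct $a,a'\in M$, Lemma 3.2 gives a map $W$ and a tuple $z_*\in M^e$ with
$$aW(b,z_*)=a'.\tag{1}$$
The polynomial $q(x)=aW(x,z_*)$ maps $K$ into $M$, with $q(1)=a$ and $q(b)=a'$. So $\mathcal F$ is nonempty. Moreover, $F(M)$ is infinite for every $F\in\mathcal F$. Otherwise, choosing $a,a'$ with $F(a)\ne F(a')$, the function $F\circ q$ would contradict Lemma 3.3.

Fix $F\in\mathcal F$ and $h\in K$. Choose $a,a'\in M$ such that $F(a)$, $F(a')$ and $h$ are distinct, and take $W,z_*$ as in (1). Enumerate $K=\{k_0,k_1,\dots\}$ with $k_0=b$.

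We construct admissible functions $P_n:K\times K^{d_n}\to K$ and finite sets $A_n\subseteq M^{d_n}$ satisfying
$$\text{for every }x\in K\text{ there is }z\in A_n\text{ with }F(P_n(x,z))\ne h.\tag{$*_n$}$$
Start with $P_0(x,z)=aW(x,z)$ and $A_0=\{1\}$. Since $P_0(x,1)=a$, condition $(*_0)$ holds.

Given $P_n$ and $A_n$, choose $g_n\in M^{d_n}$ such that
$$v_n:=F(P_n(k_n,g_n))\ne h.$$
For $n=0$ take $g_0=z_*$, and for $n>0$ use $(*_n)$. Define
$$c_n=v_n^{-1}h\ne1,\qquad E_n(x)=v_n^{-1}F(P_n(x,g_n)).$$
The admissible function $E_n$ equals $1$ at $k_n$. It equals the single element $c_n$ at every $x$ with $F(P_n(x,g_n))=h$.

By Lemma 3.2, there are a selector $W_n$ and a finite set $A_{n+1}\subseteq M^{d_{n+1}}$ containing $1$ such that
$$A_n\subseteq g_nW_n(c_n,A_{n+1}).$$
Put
$$P_{n+1}(x,z)=P_n\bigl(x,\ g_nW_n(E_n(x),z)\bigr).$$

To check $(*_{n+1})$, fix $x$. If $F(P_n(x,g_n))\ne h$, take $z=1$. Otherwise $E_n(x)=c_n$. Then the second argument of $P_n$ takes every value in $A_n$ as $z$ ranges over $A_{n+1}$, and $(*_n)$ applies.

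Now consider the acyclic system with the single input $x$ and the equations
$$y=P_0(x,z_0),\qquad z_n=g_nW_n(E_n(x),z_{n+1})\quad(n\ge0),$$
read coordinatewise. In every solution, $y=P_n(x,z_n)$ for all $n$. If $x=k_n$, then $E_n(x)=1$, so $z_n=g_n$ and $y=P_n(k_n,g_n)$.

Thus $x$ determines $y$. By Lemma 2.3, $y=f(x)$ for an admissible function $f$. We have $F(f(k_n))=v_n\ne h$ for all $n$, so $F\circ f$ omits $h$. Also $f(1)=a$ and $f(b)=a'$, so $F\circ f\in\mathcal F$. This contradicts Lemma 2.4. ∎

This proves Theorem A(2).

## 4. Elementary amenability

For a finitely generated group $\Gamma$, let $R_n(\Gamma)$ be the intersection of $[\Gamma,\Gamma]$ with all normal subgroups of index at most $n$. There are finitely many such subgroups. So $R_n(\Gamma)$ is a characteristic subgroup with virtually abelian quotient. Chains like the following were used by Wesolek and Williams [WW] to characterize elementary amenability.

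**Proposition 4.1.** *A countable chain-complete group $K$ has no infinite sequence of nontrivial finitely generated subgroups $\Gamma_n$ with $\Gamma_{n+1}\le R_n(\Gamma_n)$ for all $n$.*

*Proof.* Suppose it has one. Call a subgroup *large* if it contains some $\Gamma_n$. The trivial subgroup is not large, and a finite intersection of large subgroups is large. Since the $\Gamma_n$ are finitely generated, the union of a chain of non-large subgroups is non-large. We also have:

> (†) If $A$ is large, $N\trianglelefteq A$, and $A/N$ is abelian or finite, then $N$ is large.

Indeed, for all sufficiently large $n$ we have $\Gamma_n\le A$ and $R_n(\Gamma_n)\le N$.

**Step 1: small normal subgroups.** By Zorn's lemma, $K$ has a maximal non-large normal subgroup. Factor it out and replace each $\Gamma_n$ by its image. The hypotheses are preserved, and now every nontrivial normal subgroup of $K$ is large.

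Suppose the intersection of all nontrivial normal subgroups were nontrivial. It would be a large minimal normal subgroup, and so abelian or finite by Theorem 3.1. By (†), the trivial subgroup would be large. Hence:

> (‡) Every $c\ne1$ in $K$ lies outside some large normal subgroup of $K$.

**Step 2: centreless sections.** Choose $N_0$ maximal among the non-large normal subgroups of $\Gamma_0$. Recursively, choose $N_{n+1}$ maximal among the non-large normal subgroups of $\Gamma_{n+1}$ that contain $N_n\cap\Gamma_{n+1}$. Then $N_n\ne\Gamma_n$, and
$$N_n\cap\Gamma_m\le N_m\qquad(m\ge n).$$

The group $\Gamma_n/N_n$ has trivial centre. Otherwise the preimage of its centre would be large by maximality, and (†) would make $N_n$ large.

**Step 3: separating families.** A finite family $\mathcal P$ of polynomial maps $K\to K$ *separates at level $n$* if, for all $z,w\in\Gamma_n$,
$$\bigl(P(z)=P(w)\text{ for all }P\in\mathcal P\bigr)\ \Longrightarrow\ z\equiv w\pmod{N_n}.$$
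Such a family is nonempty, because $N_n\ne\Gamma_n$.

*Claim.* Suppose $\mathcal P$ separates at level $n$, and let $h\in K$. There is a family $\mathcal P'$, separating at some level, whose members omit $h$ and have the form $P\circ Q$ with $P\in\mathcal P$ and $Q$ polynomial.

To prove this, we first find $g\in\Gamma_n$, an index $m\ge n$, and a normal subgroup $M$ of $K$ containing $\Gamma_m$, such that every $P\in\mathcal P$ satisfies one of:

- (a) $P$ is constantly $h$ on $g\Gamma_m$;
- (b) $h\notin P(gM)$.

Start with $g=1$, $m=n$ and $M=K$, and treat the members of $\mathcal P$ in turn. If (a) holds for $P$, change nothing. Otherwise choose $g'\in g\Gamma_m$ with $P(g')\ne h$. By (‡), there is a large normal subgroup $M'\le M$ not containing $P(g')^{-1}h$. Then $h\notin P(g'M')$, because $P(g'M')\subseteq P(g')M'$.

Replace $g$ and $M$ by $g'$ and $M'$, and increase $m$ so that $\Gamma_m\le M'$. The sets $gM$ and $g\Gamma_m$ only shrink, so the conditions already arranged persist.

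Let $S$ be a finite generating set of $\Gamma_m$, and define
$$\mathcal P'=\{\,z\mapsto P(g[s,z]) : P\in\mathcal P\text{ satisfies (b)},\ s\in S\,\}.$$
Since $S\subseteq M$, we have $g[s,z]\in gM$ for every $z\in K$. So every member of $\mathcal P'$ omits $h$.

Suppose all members of $\mathcal P'$ agree at $z,w\in\Gamma_m$, and fix $s\in S$. The points $g[s,z]$ and $g[s,w]$ lie in $g\Gamma_m\subseteq\Gamma_n$. Every $P\in\mathcal P$ agrees at these two points: by assumption in case (b), and automatically in case (a). Therefore $[s,z]$ and $[s,w]$ are congruent modulo $N_n\cap\Gamma_m$, and hence modulo $N_m$.

It follows that $zw^{-1}$ commutes with every $s\in S$ modulo $N_m$. By Step 2, $z\equiv w\pmod{N_m}$. So $\mathcal P'$ separates at level $m$, which proves the claim.

**Step 4: König's lemma.** Write $K=\{h_1,h_2,\dots\}$. The family $\{\mathrm{id}\}$ separates at level $0$. Apply the claim successively to $h_1,h_2,\dots$, recording the factorizations.

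At stage $k$ we obtain a finite nonempty set of sequences $(Q_1,\dots,Q_k)$ of polynomial maps. Each extends a sequence from stage $k-1$, and each composite $Q_1\circ\dots\circ Q_k$ omits $h_k$. König's lemma gives an infinite branch $(Q_1,Q_2,\dots)$.

In a solution of the chain $x_{k-1}=Q_k(x_k)$, the element $x_0$ would differ from every $h_k$. This contradicts chain-completeness. ∎

*Proof of Theorem A(1).* The class of elementary amenable groups is closed under directed unions. So every group outside the class has a finitely generated subgroup outside it.

If $K$ is not elementary amenable, choose such a subgroup $\Gamma_0$. Given $\Gamma_n$, the group $R_n(\Gamma_n)$ is not elementary amenable, since $\Gamma_n/R_n(\Gamma_n)$ is virtually abelian. Choose a finitely generated $\Gamma_{n+1}\le R_n(\Gamma_n)$ that is not elementary amenable. The resulting sequence contradicts Proposition 4.1. ∎

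## 5. Finitely generated and virtually solvable groups

We use two classical facts.

- Roots are unique in a torsion-free locally nilpotent group (Mal'cev). In such a group, if $x^k$ commutes with $y$ for some $k\ge1$, then so does $x$. Also, a nontrivial element with roots of all orders lies in a copy of $\mathbb Q$.
- Let $S$ be solvable and $b\in S$. If some iterate of $z\mapsto[z,b]$ is trivial on $S$, then $b$ lies in the Hirsch–Plotkin radical of $S$, its largest locally nilpotent normal subgroup (Gruenberg; see [Ro, §12.3]).

**Lemma 5.1.** *Let $K$ be countable and chain-complete, and let $A\trianglelefteq K$ be torsion-free abelian with no copy of $\mathbb Q$. Suppose that a polynomial map $\theta:K\to A$ restricts to an endomorphism of $A$. Then some iterate $\theta^n$ is trivial.*

*Proof.* Write $A$ additively, and note that $\bigcap_{l\ge1}lA=0$. Suppose that no iterate is trivial. Since $\theta(K)\subseteq A$, no iterate is trivial on $A$. Consider the maps
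$$P(z)=a+k\theta^n(z)\qquad(a\in A,\ k,n\ge1).$$
Each is nonconstant on $A$. Given $P$ and $h\in K$, choose $a'\in A$ with $P(a')\ne h$, and then $l\ge1$ with $h\notin P(a')+lA$. The map
$$P(a'+l\theta(z))=P(a')+kl\,\theta^{n+1}(z)$$
has the same form and omits $h$. This contradicts Lemma 2.4. ∎

*Proof of Theorem A(3).* By Zorn's lemma, an infinite finitely generated group has an infinite quotient in which every nontrivial normal subgroup has finite index. So we may assume that $K$ itself is infinite and has this property.

Put $\Gamma_0=K$ and $\Gamma_{n+1}=R_n(\Gamma_n)$. These subgroups are normal in $K$. While they are nontrivial, they have finite index and are finitely generated. By Proposition 4.1 there is a last nontrivial one, and it is virtually abelian.

Hence $K$ has a normal subgroup $A\cong\mathbb Z^r$, with $r\ge1$, of some finite index $e$. The map $\theta(z)=z^e$ contradicts Lemma 5.1. ∎

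**Lemma 5.2.** *Let $F$ be torsion-free and locally nilpotent with no copy of $\mathbb Q$, and let $Y\trianglelefteq F$. Then $F/C_F(Y)$ is torsion-free and has no copy of $\mathbb Q$.*

*Proof.* Torsion-freeness follows from uniqueness of roots. Suppose that $d\notin C_F(Y)$ has roots of all orders modulo $C_F(Y)$. Choose $y\in Y$ not commuting with $d$. Replacing $y$ by a suitable iterated commutator $[y,d,\dots,d]$, we may assume that $w=[y,d]$ is nontrivial and commutes with $d$.

Given $k\ge1$, choose $r\in F$ such that $e=r^k$ lies in $dC_F(Y)$. Then $[y,e]=w$, and $e$ commutes with $w$. So $e^y=ew^{-1}$ commutes with $e$. Their $k$-th roots $r^y$ and $r$ therefore commute, and
$$(r^{-1}r^y)^k=e^{-1}e^y=w^{-1}.$$
Thus $w\ne1$ has roots of all orders in $F$, a contradiction. ∎

**Lemma 5.3.** *Let $K$ be countable and chain-complete. Let $F\trianglelefteq K$ be solvable, torsion-free and locally nilpotent, with no copy of $\mathbb Q$. Let $b\in K$ and $T(z)=[z,b]$. If some iterate of $T$ maps $K$ into $F$, then some iterate of $T$ is trivial.*

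*Proof.* We use induction on the derived length of $F$, the case $F=1$ being trivial. Let $A$ be the last nontrivial term of the derived series of $F$, and put $Z=C_F(C_F(A))$. This is the centre of $C_F(A)$, so it is abelian, contains $A$, and is normal in $K$.

By Lemma 5.2, the subgroup $F/Z$ of $K/Z$ satisfies the hypotheses, and it has smaller derived length. Thus $T^m(K)\subseteq Z$ for some $m\ge1$. Since $T$ restricts to an endomorphism of $Z$, Lemma 5.1 applies to $\theta=T^m$. ∎

*Proof of Theorem A(4).* Suppose that $K\ne1$ is torsion-free and virtually solvable, with no copy of $\mathbb Q$. Let $S$ be a solvable normal subgroup of finite index $e$. It is nontrivial, since $K$ is infinite. Let $F$ be the Hirsch–Plotkin radical of $S$, which is normal in $K$.

Suppose $F\ne S$, and let $B/F$ be the last nontrivial term of the derived series of $S/F$. Then $B\trianglelefteq K$. For $b\in B\setminus F$, the map $T(z)=[z,b]$ satisfies $T^2(K)\subseteq[B,B]\le F$. By Lemma 5.3 some iterate of $T$ is trivial. Gruenberg's theorem gives $b\in F$, a contradiction. Hence $S$ is locally nilpotent.

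Since $S$ contains no copy of $\mathbb Q$, there are $c\in S$ and $k\ge1$ such that $c$ has no $k$-th root in $S$. Replacing $k$ by a multiple, assume that $e$ divides $k$. Each map $z\mapsto az^k$ with $a\in S$ sends $K$ into $S$ and is injective on $S$.

Write $S=\{h_1,h_2,\dots\}$, and choose maps $Q_n(z)=a_nz^k$ recursively. There is at most one $y\in S$ with $Q_1\circ\dots\circ Q_{n-1}(y)=h_n$. If it exists, put $a_n=yc^{-1}$, so that $y\notin Q_n(S)$. Otherwise put $a_n=1$. In both cases
$$h_n\notin Q_1\circ\dots\circ Q_n(S).$$

In any solution of $x_{n-1}=Q_n(x_n)$, all the $x_n$ lie in $S$. Hence $x_0\in S$ differs from every $h_n$, a contradiction. ∎

This completes the proof of Theorem A.

## 6. Proofs of the corollaries

*Corollary B.* Give $\prod_{n\in\mathbb N}G_n$ the product of the discrete topologies, which is completely metrizable. Let $H$ be a countable quotient of a nonprincipal ultraproduct of the $G_n$. The kernel of $\prod_nG_n\to H$ contains the dense subgroup $\bigoplus_nG_n$. So $K=H$ in Theorem A, and parts (1)–(3) apply. Conversely, a finite group is isomorphic to its own ultrapower. ∎

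*Corollary C.* For a surjection $\varphi$, the group $K$ is normal in $H$. Theorem A(2) or A(1), respectively, forces $K=1$. So $\ker\varphi$ equals its closure, which is open. ∎

*Corollary D.* The open subgroup $\overline{\ker\varphi}$ has finite index if $G$ is compact, and equals $G$ if $G$ is connected. So $K$ has finite index in the quotient $\varphi(G)$. If that quotient is finitely generated, then so is $K$. Apply Theorem A(1) and A(3). ∎

*Corollary E.* Both forms of slenderness pass to subgroups. Conversely, Theorem A shows that a homomorphism to $H$ has elementary amenable image on an open subgroup, respectively on some $\mathbb H^s$. Open subgroups of completely metrizable groups are completely metrizable, and shifting the letters identifies $\mathbb H^s$ with $\mathbb H$. This proves (1).

Under the hypothesis of (2), suppose that $H$ is torsion-free and has no copy of $\mathbb Q$. Theorem A(1) and A(4) give $K=1$, so $H$ is both cm-slender and n-slender.

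For the well-known converse, suppose that $H$ contains the additive group of a prime field $k$. Choose a linear functional on $k^{\mathbb N}$ that equals $1$ on every standard basis vector. It induces a discontinuous homomorphism $\mathbb Z^{\mathbb N}\to H$. Its composite with the exponent-sum map $\mathbb H\to\mathbb Z^{\mathbb N}$ kills no $\mathbb H^s$.

Finally, amenable linear groups in characteristic zero are virtually solvable by the Tits alternative. An elementary amenable group of finite cohomological dimension is torsion-free and has finite Hirsch length [Hi]. Such a group is virtually solvable by Hillman and Linnell [HL]. ∎
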